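\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1in,top=1.2in,right=1in,bottom=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title{\bfseries The non-existence of sharp configurations\\ with more than six inner products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sharp configuration is a spherical $(2s-1)$-design in $\mathbb{R}^n$ with exactly $s$ inner products between distinct points. Such sets attain Levenshtein's linear programming bound, and Cohn and Kumar proved that they are universally optimal. Tight designs are a special case, and Bannai and Damerell showed that their strength is at most $11$ when $n\geq 3$. For general sharp configurations, the known bounds on $s$ depend on the dimension.

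We prove that $s\leq 6$ for every sharp configuration in every dimension $n\geq 3$. The minimal vectors of the Leech lattice show that this is best possible. We also prove that a $(2s-2)$-design with $s$ distances has $s\leq 26$, in any sphere or projective space other than the circle. As in the non-existence proofs for Moore polygons, we show that a combination of consecutive orthogonal polynomials cannot have only rational roots. The main tool is a $3$-adic study of the equilibrium equations satisfied by these roots.
\end{abstract}

\section{Introduction}

Let $X$ be a finite subset of the unit sphere $S^{n-1}\subset\mathbb{R}^n$. The number $s$ of inner products between distinct points of $X$ is the \emph{degree} of $X$. The set $X$ is a \emph{$t$-design} if every polynomial of degree at most $t$ has the same average over $X$ as over the sphere, and the largest such $t$ is its \emph{strength}. Delsarte, Goethals, and Seidel \cite{DGS} proved that $t\leq 2s$, and that $X$ carries an association scheme when $t\geq 2s-2$. Sets with $t\geq 2s-2$ are called \emph{Delsarte codes}, and sets with $t\geq 2s-1$ are called \emph{sharp configurations}.

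Sharp configurations are the equality cases of Levenshtein's linear programming bound for spherical codes \cite{Lev}. Cohn and Kumar \cite{CK} showed that they minimize the energy for every completely monotonic function of the squared distance. In the plane, the regular polygons give examples of every degree. For $n\geq 3$, the known examples with $s\geq 3$ have the following parameters, see \cite[Table 1]{CK}.

\begin{center}
\begin{tabular}{|c|cccc|cc|c|}
\hline
$s$ & 3&3&3&3&4&4&6\\
\hline
$n$ & 3&7&22&23&8&23&24\\
$|X|$ & 12&56&891&552&240&4600&196560\\
\hline
\end{tabular}
\end{center}

The classification of sharp configurations and of Delsarte codes is a long-standing problem, see \cite{BB,BNS,Lev}. We settle the following part of it.

\begin{problem}\label{prob}
Is the degree of a sharp configuration, or of a Delsarte code, bounded by an absolute constant when $n\geq 3$? What is the largest degree of a sharp configuration?
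\end{problem}

A design is \emph{tight} if its size meets the lower bound of \cite{DGS}. The tight designs are the sets with $t=2s$ and the antipodal sets with $t=2s-1$. Bannai and Damerell \cite{BD} proved that a tight $t$-design with $n\geq 3$ satisfies
\begin{equation}\label{eq:BD}
t\in\{1,2,3,4,5,7,11\},
\end{equation}
and Bannai and Hoggar \cite{BH} treated tight designs in projective spaces. The inner products of a tight design are determined by $n$ and $t$. Those of a general sharp configuration also depend on $|X|$, and much less is known. A theorem of Martin and Williford \cite{MW} bounds the degree of a Delsarte code in terms of $n$. Boyvalenkov, Nozaki, and Safaei \cite{BNS} proved that a Delsarte code with $n,s\geq 3$ has rational inner products unless it is the icosahedron. Boyvalenkov and Safaei \cite{BS} studied sharp configurations of degrees $3$ and $4$. To our knowledge, no bound on $s$ independent of $n$ has been proved before.

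Our approach comes from the corresponding problem for graphs. There, the equality cases of the linear programming bound are the Moore polygons, which are the distance-regular graphs of diameter $d$ and girth at least $2d-1$. Their non-trivial eigenvalues are the roots of a combination of two consecutive orthogonal polynomials, and a theorem of Bannai and Ito \cite{BI} forces these roots to be rational. Cioab\u{a}, Gupta, Nozaki, and Xiang \cite{CGNX} recently excluded two families of Moore polygons by showing that the coefficients of this polynomial are incompatible with rational roots. We carry out this plan on the sphere. The result is an analogue of the theorem of Damerell and Georgiacodis \cite{DG} that non-trivial Moore polygons have diameter at most $5$.

In Section \ref{sec:poly}, we describe the polynomial whose roots are the distances of a design. Its roots satisfy electrostatic equilibrium equations of the kind that go back to Stieltjes \cite[Section 6.7]{Sze} and Shohat \cite{Sho}.

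In Section \ref{sec:equi}, we study these equations over the $3$-adic numbers. We show that the number of roots is bounded in terms of the number of fixed charges, whatever the values of the charges. This removes the dependence on the dimension. Local arguments have a long history in this subject: Newton polygons and reduction modulo small primes are used in \cite{BD,DG,Fug}, and Sawa and Uchida \cite{SU} excluded certain rational quadrature formulas for particular classical weights. Our count is similar in spirit to Lenstra's bound \cite{Len} for the $p$-adic roots of sparse polynomials.

In Section \ref{sec:delsarte}, we prove the following for all spheres and projective spaces other than the circle:
\begin{enumerate}
\item A $t$-design of degree $s$ with rational distances satisfies $t\leq (15s+10)/8$.
\item A Delsarte code has degree at most $26$.
\end{enumerate}

In Sections \ref{sec:eight} and \ref{sec:seven}, we exclude sharp configurations of degree $s\geq 8$ and $s=7$, respectively. This gives our main result, Theorem \ref{thm:main}: a sharp configuration in $S^{n-1}$ with $n\geq 3$ satisfies
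\[
s\leq 6\qquad\text{and}\qquad t\leq 11.
\]
Both bounds are attained by the minimal vectors of the Leech lattice.

\section{The distances of a design}\label{sec:poly}

Let $\Omega$ be the sphere $S^{n-1}$ or the projective space $\mathbb{K}P^{n-1}$, where $n\geq 3$ and $\mathbb{K}\in\{\mathbb{R},\mathbb{C},\mathbb{H},\mathbb{O}\}$, with $n=3$ if $\mathbb{K}=\mathbb{O}$. Scale the geodesic distance $\vartheta$ so that $\Omega$ has diameter $\pi$. By the \emph{distance} between $p,q\in\Omega$ we mean the number $z(p,q)=\sin^2(\vartheta(p,q)/2)$. On the sphere, $z(p,q)=(1-\langle p,q\rangle)/2$.

We recall some standard facts from \cite{DGS,Hog,Lev}. The distance between two random points has a distribution $\mu$ on $[0,1]$ with density proportional to $z^{a-1}(1-z)^{b-1}$. Here $a=b=(n-1)/2$ for the sphere, while $b=\frac12\dim_{\mathbb{R}}\mathbb{K}$ and $a=(n-1)b$ for $\mathbb{K}P^{n-1}$. The $j$-th eigenspace $V_j$ of the Laplacian has reproducing kernel $Q_j(z(p,q))$, where $Q_j\in\Q[z]$ is an orthogonal polynomial of degree $j$ for $\mu$. The dimensions $h_j=\dim V_j$ satisfy
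\[
\frac{h_{j+1}}{h_j}=\frac{2j+a+b+1}{2j+a+b-1}\cdot\frac{(j+a+b-1)(j+a)}{(j+b)(j+1)}>1,
\]
since $a\geq 1$. Also, $V_iV_j\subset V_0+\dots+V_{i+j}$. A finite set $X\subset\Omega$ is a $t$-design if every function in $V_0+\dots+V_t$ has the same average over $X$ as over $\Omega$. Its degree is the number of its non-zero distances, and Delsarte codes are defined as before.

Throughout this section, $X$ is a $t$-design with $t\geq1$ and with non-zero distances $z_1,\dots,z_s$. For spheres, the next lemma is contained in \cite{BNS}. We give a short proof that covers all the spaces.

\begin{lemma}\label{lem:rational}
If $t\geq 2s-2$ and $s\geq 6$, then $z_1,\dots,z_s$ are rational.
\end{lemma}
\begin{proof}
For $0\leq j\leq s-1$, let $E_j=|X|^{-1}\bigl(Q_j(z(p,q))\bigr)_{p,q\in X}$. By the design property, these are mutually orthogonal idempotents, and $E_j$ has rank $h_j$. The idempotent $E_s=I-\sum_{j<s}E_j$ is not zero, since $\sum_{j<s}Q_j$ cannot have $s$ roots. Hence $E_0,\dots,E_s$ form a basis of the complex span of the $s+1$ distance matrices of $X$. This span is therefore an algebra whose primitive idempotents are the $E_j$.

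Let $\phi$ be a field automorphism of $\mathbb{C}$. Acting on the entries, $\phi$ permutes the $E_j$ and preserves their ranks. Assume that $\phi(z_i)\neq z_i$ for some $i$. Then $\phi$ moves $E_1$. As the $h_j$ are distinct, $\phi$ exchanges $E_1$ and $E_s$ and fixes $E_2,\dots,E_{s-1}$. Thus $Q_j(\phi(z_i))=Q_j(z_i)$ for $2\leq j\leq 5$. The three-term recurrence writes $zQ_3$ and $zQ_4$ as combinations of $Q_2,\dots,Q_5$, so
\[
(\phi(z_i)-z_i)Q_3(z_i)=(\phi(z_i)-z_i)Q_4(z_i)=0.
\]
This is impossible, because consecutive orthogonal polynomials have no common root. Hence every automorphism of $\mathbb{C}$ fixes every $z_i$.
\end{proof}

Put
\[
f(z)=\prod_{i=1}^s(z-z_i),\qquad A=a+1,\qquad B=b.
\]
Averaging the polynomial $zg(z)$ over all pairs of points of $X$ gives positive rational numbers $\rho_i$ such that
\begin{equation}\label{eq:quad}
\int_0^1 g(z)\,z\,d\mu=\sum_{i=1}^s\rho_i\,g(z_i)\qquad\text{whenever }\deg g\leq t-1.
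\end{equation}
The measure $z\,d\mu$ has density proportional to $z^{A-1}(1-z)^{B-1}$. Taking $g=f^2$ shows that $t\leq 2s$.

The following lemma is a form of Shohat's differential equation \cite{Sho}.

\begin{lemma}\label{lem:shohat}
Suppose that $z_1,\dots,z_s$ are rational. There is a non-zero $\Lambda\in\Q[z]$ of degree at most $2s-t$ such that, for every $z_i\neq 1$, we have $\Lambda(z_i)\neq 0$ and
\begin{equation}\label{eq:stieltjes}
\sum_{j\neq i}\frac{2}{z_i-z_j}+\frac{A}{z_i}+\frac{B}{z_i-1}-\frac{\Lambda'(z_i)}{\Lambda(z_i)}=0.
\end{equation}
If $1$ is a distance of $X$, then $\Lambda(1)=0$.
\end{lemma}
\begin{proof}
Let $\tau(z)=A(1-z)-Bz$, and consider the non-zero rational function
\[
R(z)=\sum_{i=1}^s\rho_i\left(\frac{z_i(1-z_i)}{(z-z_i)^2}+\frac{\tau(z_i)}{z-z_i}\right).
\]
In its expansion at infinity, the coefficient of $z^{-k-1}$ is $\sum_i\rho_ig_k(z_i)$, where $g_k=kz^k(1-z)+\tau z^k$. The function $g_kz^{A-1}(1-z)^{B-1}$ is the derivative of $z^{A+k}(1-z)^B$, so its integral over $[0,1]$ is zero. By \eqref{eq:quad}, the coefficient vanishes for $k\leq t-2$. Hence $\Lambda=Rf^2$ is a polynomial of degree at most $2s-t$.

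If $z_i=1$, then $R$ has a simple pole at $1$, and so $\Lambda(1)=0$. If $z_i\neq 1$, then the pole at $z_i$ is double, and so $\Lambda(z_i)\neq 0$. Comparing the two polar coefficients of $R=\Lambda/f^2$ at this point, we get
\[
\frac{\tau(z_i)}{z_i(1-z_i)}=\frac{\Lambda'(z_i)}{\Lambda(z_i)}-\frac{f''(z_i)}{f'(z_i)},
\]
which is \eqref{eq:stieltjes}.
\end{proof}

We write $(c)_j=c(c+1)\cdots(c+j-1)$.

\begin{lemma}\label{lem:coef}
If $t\geq 2s-1$ and $s\geq 2$, then there is a polynomial $\ell$ of degree at most $1$ such that
\begin{equation}\label{eq:coef}
f(z)=\sum_{j=0}^s(-1)^j\binom{s}{j}\frac{(A+B+s-2)_j}{(A)_j}\,\ell(j)\,z^j.
\end{equation}
The polynomial $f(1-z)$ has an expansion of the same form, with $A$ and $B$ exchanged.
\end{lemma}
\begin{proof}
Define the numbers $\ell(0),\dots,\ell(s)$ by \eqref{eq:coef}. For $0\leq i\leq s-2$, equation \eqref{eq:quad} gives $\int f(z)(1-z)^iz\,d\mu=0$. By the beta integral, this says that
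\[
\sum_{j=0}^s(-1)^j\binom sj\ell(j)\,(A+B+i+j)_{s-2-i}=0.
\]
The last factor is a polynomial in $j$ of degree exactly $s-2-i$. We thus have $s-1$ independent linear conditions, and their solution space is spanned by $\ell(j)=1$ and $\ell(j)=j$. The proof for $f(1-z)$ is the same.
\end{proof}

\section{Equilibria over the $3$-adic numbers}\label{sec:equi}

Let $v$ be the valuation on $\overline{\Q}_3$ with $v(3)=1$. Congruences are taken in its valuation ring.

An \emph{equilibrium} consists of a finite set $Z\subset\Q_3$ of \emph{roots}, a finite Galois-invariant set $S\subset\overline{\Q}_3\cup\{\infty\}$ of \emph{singular points} disjoint from $Z$, and a \emph{charge} $c_y\in\Z_3$ for each $y\in Z\cup S$. We require that every root has charge $2$, that the total charge is $2$, and that
\begin{equation}\label{eq:equi}
\sum_{y\neq z}\frac{c_y}{z-y}=0\qquad\text{for every }z\in Z.
\end{equation}
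Here and below, $y$ runs over $Z\cup S$, and the term $y=\infty$ is omitted.

This notion is preserved by every fractional linear transformation over $\Q_3$ that keeps the roots finite. For affine maps this is clear. For inversion, it follows from the condition on the total charge and the identity
\[
\frac{1}{1/z-1/y}=z-\frac{z^2}{z-y}.
\]
If $Y$ is a set of $k$ roots, then multiplying \eqref{eq:equi} by $z$ and summing over $Y$ gives
\begin{equation}\label{eq:sum}
k(k-1)+\sum_{y\notin Y}c_y\sum_{z\in Y}\frac{z}{z-y}=0.
\end{equation}

A \emph{ball} is a set $y_0+3^k\Z_3$ with $y_0\in\Q_3$ and $k\in\Z$. It is the union of three maximal proper sub-balls, its \emph{children}. Its \emph{weight} is the number of finite singular points $y$ with $v(y-y_0)>k-1$. The weights of the children add up to at most the weight of the ball.

\begin{lemma}\label{lem:zero}
A ball of weight $0$ contains at most one root.
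\end{lemma}
\begin{proof}
Otherwise, take a smallest sub-ball with at least two roots, and move it to $\Z_3$ by an affine map. Its set of roots $Y$ has size $k\in\{2,3\}$, and these roots are distinct modulo $3$. Every other finite $y$ has $v(y)\leq -1$, so $z/(z-y)\equiv -z/y\pmod 9$ for $z\in Y$. By \eqref{eq:sum},
\[
k(k-1)\equiv\Bigl(\sum_{z\in Y}z\Bigr)\Bigl(\sum_{y\notin Y}\frac{c_y}{y}\Bigr)\pmod 9.
\]
The second factor is divisible by $3$, which excludes $k=2$. If $k=3$, then the first factor is also divisible by $3$, and we get $6\equiv 0\pmod 9$.
\end{proof}

We say that a root $z$ lies at \emph{level} $v(z)$. Let $T_j$ be the total charge of the finite points $y$ with $v(y)>j$.

\begin{lemma}\label{lem:annulus}
Let $k\leq l$ be integers, and suppose that every finite singular point $y$ has $v(y)\leq k-1$ or $v(y)\geq l+1$. Then each level $j\in[k,l]$ contains at most two roots, and
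\begin{enumerate}
\item[$(1)$] if it contains one root, then $T_j\equiv 0\pmod 3$;
\item[$(2)$] if it contains two roots, then $T_j\equiv -1\pmod 9$.
\end{enumerate}
These levels contain at most four roots in total.
\end{lemma}
\begin{proof}
Level $j$ is the union of the balls $\pm3^j+3^{j+1}\Z_3$, and both have weight $0$. Hence it contains at most two roots, and two such roots $z,z'$ satisfy $v(z+z')>j$. All other finite points $y$ have $|v(y)-j|\geq 1$.

For a root $z$ at level $j$, the quotient $z/(z-y)$ is congruent modulo $3$ to $1$ if $v(y)>j$, and to $0$ if $v(y)<j$. Thus \eqref{eq:sum} gives (1). For two roots $z,z'$ at level $j$, we have, modulo $9$,
\[
\frac{z}{z-y}+\frac{z'}{z'-y}\equiv
\begin{cases}
2+y(1/z+1/z')\equiv 2 &\text{if }v(y)>j,\\
-(z+z')/y\equiv 0&\text{if }v(y)<j.
\end{cases}
\]
Thus \eqref{eq:sum} gives $2+2T_j\equiv 0\pmod 9$, which is (2).

List the sizes of the non-empty levels in order of decreasing $j$. Passing a level of size $1$ or $2$ increases $T_j$ by $2$ or $4$, respectively. By (1) and (2), the sizes alternate. The pattern $2,1,2$ cannot occur, since $T_j$ and $T_j+6$ cannot both be $-1$ modulo $9$. Hence the list is a part of $1,2,1$.
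\end{proof}

The singular point counted by a ball of weight $1$ is Galois-invariant, so it lies in the ball.

\begin{lemma}\label{lem:one}
A ball of weight $1$ contains at most three roots. If it contains at least two, then the charge $c$ of its singular point satisfies $c\equiv -1\pmod 9$.
\end{lemma}
\begin{proof}
Move the ball to $3\Z_3$ and its singular point to $0$. Apply Lemma \ref{lem:annulus} with $k=1$ and $l$ large. It suffices to show that the list of sizes does not begin with $1,2$.

Assume that it does, and let $z$ be the single root and $y_1,y_2$ the pair. Then $c+2\equiv-1\pmod 9$. The remaining finite non-zero points $y$ have $v(y)\leq v(z)-2$. Therefore, \eqref{eq:sum} with $Y=\{z\}$ gives
\[
c\equiv 2z(1/y_1+1/y_2)\equiv 0\pmod 9,
\]
a contradiction.
\end{proof}

The projective line $\Q_3\cup\{\infty\}$ is the union of four \emph{residue classes}, those of $0,1,-1$ and $\infty$. They are permuted by $\mathrm{GL}_2(\Z_3)$. The first three are balls, and we regard the last one as the ball $3\Z_3$ in the coordinate $1/z$.

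\begin{lemma}\label{lem:three}
Suppose that $S\subset\Q_3\cup\{\infty\}$, and that some residue class contains exactly one singular point and three roots. Then the total charges of the other three classes are pairwise distinct modulo $3$. Moreover, a class with no singular point contains no root.
\end{lemma}
\begin{proof}
Choose one of the other three classes. Using $\mathrm{GL}_2(\Z_3)$, move a point of it that is not a root to $\infty$, and move the given singular point to $0$. Let $c$ be the charge at $0$, let $Y$ be the set of three roots, and let $U_\pm$ be the total charge of the class of $\pm1$. By \eqref{eq:sum},
\[
3(c+2)\equiv\Bigl(\sum_{z\in Y}z\Bigr)(U_+-U_-)\pmod 9.
\]
The left-hand side is $3$ modulo $9$ by Lemma \ref{lem:one}, and the first factor on the right is divisible by $3$. Hence $U_+\not\equiv U_-\pmod 3$, which proves the first claim.

Now assume that the chosen class has a root and no singular point. Apply the inversion, which fixes the classes of $\pm1$. By Lemma \ref{lem:zero}, the root becomes the only point of $Z\cup S$ in $3\Z_3$. Equation \eqref{eq:equi} at this root gives $U_+\equiv U_-\pmod 3$, a contradiction.
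\end{proof}

\begin{proposition}\label{prop:ball}
A ball of weight $w\geq 1$ contains at most $8w-5$ roots.
\end{proposition}
\begin{proof}
We use induction on $w$. The case $w=1$ is Lemma \ref{lem:one}. For $w\geq 2$, the ball has a smallest sub-ball of weight $w$. After a translation, the two balls are $3^k\Z_3\supset 3^{k'}\Z_3$. Every finite singular point $y$ has $v(y)\leq k-1$ or $v(y)>k'-1$. Let $w_1,w_2,w_3<w$ be the weights of the children of $3^{k'}\Z_3$.

\smallskip
\noindent Case 1: $w_1+w_2+w_3=w$. Then the $w$ singular points have $v(y)\geq k'$. By Lemma \ref{lem:annulus}, the levels $k,\dots,k'-1$ contain at most four roots. At least two of the $w_i$ are positive, so by induction and Lemma \ref{lem:zero} the children contain at most $8w-10+1$ roots. The total is at most $8w-5$.

\smallskip
\noindent Case 2: $w_1+w_2+w_3<w$. One of the $w$ singular points is not counted by any child, so it is not in $\Q_3$. Its conjugates are not counted by any child either, and thus $w_1+w_2+w_3\leq w-2$. The levels $k,\dots,k'-2$ contain at most four roots by Lemma \ref{lem:annulus}. If $k'>k$, then level $k'-1$ contains at most two roots by Lemma \ref{lem:zero}. A child of weight $w_i$ contains at most $8w_i+1$ roots. The total is at most $6+8(w-2)+3<8w-5$.
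\end{proof}

\section{An absolute bound for Delsarte codes}\label{sec:delsarte}

Let $X$ be a design with rational distances, and let $\Lambda$ be as in Lemma \ref{lem:shohat}. Take the distances other than $0$ and $1$ as roots. Place the charge $A$ at $0$, the charge $B$ at $1$, and the charge $-1$ at each zero of $\Lambda$, counted with multiplicity. Charges at the same point are added. Choose the charge at $\infty$ so that the total is $2$. Since $A,B\in\frac12\Z\subset\Z_3$, equation \eqref{eq:stieltjes} says that this is an equilibrium.

\begin{theorem}\label{thm:rational}
If $X\subset\Omega$ is a $t$-design of degree $s$ whose distances are rational, then
\[
t\leq\frac{15s+10}{8}.
\]
\end{theorem}
\begin{proof}
We may assume that $t\geq1$. The weights of the four residue classes add up to at most $|S|$, and the classes of $0,1,\infty$ have positive weight. By Proposition \ref{prop:ball} and Lemma \ref{lem:zero},
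\[
|Z|\leq 8|S|-14.
\]
If $1$ is not a distance, then $|Z|=s$ and $|S|\leq 2s-t+3$. If $1$ is a distance, then $|Z|=s-1$ and $|S|\leq 2s-t+2$, because $\Lambda(1)=0$. In both cases, $s\leq 8(2s-t)+10$.
\end{proof}

\begin{theorem}\label{thm:delsarte}
A Delsarte code in $\Omega$ has degree at most $26$.
\end{theorem}
\begin{proof}
If $s\geq 6$, then the distances are rational by Lemma \ref{lem:rational}. Theorem \ref{thm:rational} with $t=2s-2$ gives $s\leq 26$.
\end{proof}

\section{The non-existence of sharp configurations with $s\geq 8$}\label{sec:eight}

In this section and the next, $X\subset S^{n-1}$ is a sharp configuration with $n\geq 3$ and $s\geq 7$. Its inner products are rational by Lemma \ref{lem:rational}.

First we note that $-1$ is not one of them. Otherwise, the design property applied to the polynomial $zf(z)/(z-1)$ shows that every point of $X$ has its antipode in $X$. Then $X$ is a tight $(2s-1)$-design \cite[Theorem 6.8]{DGS}, contrary to \eqref{eq:BD}.

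We use the coordinate $x=1-2z$, in which the roots of the equilibrium are the $s$ inner products. Since $\deg\Lambda\leq 1$, the other charges are
\begin{equation}\label{eq:charges}
A=\frac{n+1}{2}\ \text{ at }1,\qquad B=\frac{n-1}{2}\ \text{ at }-1,\qquad C=3-2s-n\ \text{ at }\infty,
\end{equation}
and the charge $-1$ at one point $\xi\in\Q\cup\{\infty\}$, which may coincide with one of these three.

We recall the facts about Newton polygons that we need. The polygon of $g=\sum g_ju^j\in\Q_p[u]$ is the lower convex hull of the points $(j,v(g_j))$, and we refer to these points by their indices. An edge of slope $-\sigma$ and horizontal length $k$ corresponds to $k$ roots of valuation $\sigma$. If $g$ splits over $\Q_p$, then $\sigma$ is an integer, and the reduction of a primitive multiple of $g(p^\sigma y)$ splits over $\mathbb{F}_p$. The terms of this reduction correspond to the points on the edge.

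\begin{lemma}\label{lem:four}
The residue class of $\xi$ contains at most four roots.
\end{lemma}
\begin{proof}
If this is the class of $x=0$, then Lemma \ref{lem:one} applies. Otherwise, it becomes $3\Z_3$ in one of the coordinates $u=z$, $1-z$, $1/z$. Its only singular points are then $0$ and $\xi$. Each positive level contains at most three roots. Indeed, a level without $\xi$ contains at most two by Lemma \ref{lem:zero}, and for the level of $\xi$ we rescale and use Lemmas \ref{lem:zero}, \ref{lem:one}, and \ref{lem:three}.

By Lemma \ref{lem:coef}, the roots in the coordinate $u$ are those of a polynomial with coefficients
\[
g_j=(-1)^j\binom sj\frac{(c')_j}{(c)_j}\,\ell(j),
\]
where $c,c'\in\Z_3$, and $\ell\in\Z_3[j]$ is primitive of degree at most $1$. For $u=1/z$, this follows by reversing \eqref{eq:coef}, with $c=C$ and $c'=1-s-A$. Put
\[
\gamma_j=v(g_j),\qquad \lambda_j=v(\ell(j)),\qquad \kappa_j=v(c+j-1).
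\]
If $i<j$ and $g_j\neq0$, then
\begin{equation}\label{eq:drop}
\gamma_i-\gamma_j\leq\lambda_i-\lambda_j+\sum_{k=i+1}^j\bigl(v(k)+\kappa_k\bigr).
\end{equation}
The indices with $\lambda_j>0$, if there are any, form one congruence class modulo $3$, and at most one $j\in[0,7]$ has $\lambda_j\geq 2$. The same holds for $\kappa_j$. All upper bounds below follow from these facts and \eqref{eq:drop}.

Assume that five roots have positive valuation. Let $I\leq 4$ and $J\geq 5$ be the ends of the edge over $[4,5]$. Edges of negative slope have length at most $3$, so $I\geq 2$ and $J\leq I+3$. This edge has slope at most $-1$, and the previous edge has slope at most $-2$. Hence
\begin{equation}\label{eq:slopes}
\gamma_i-\gamma_J\geq J-i\quad(i<J),\qquad\qquad \gamma_i-\gamma_I\geq 2(I-i)\quad(i<I).
\end{equation}

We claim that $\kappa_{I-1}\geq 2$ or $\kappa_I\geq 2$. If not, then $4\leq\gamma_{I-2}-\gamma_I\leq\lambda_{I-2}+2$. Thus $\lambda_{I-2}>0$ and $\lambda_{I-1}=0$. Now $2\leq\gamma_{I-1}-\gamma_I\leq v(I)+\kappa_I$ forces $I=3$ and $\kappa_3=1$. Then $\lambda_0=0$ and $\gamma_0-\gamma_3\leq 2$, contrary to \eqref{eq:slopes}. This proves the claim. In particular, $\kappa_{I+1}=0$, and $\kappa_k\leq 1$ for $I<k\leq 7$.

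\smallskip
\noindent Case 1: $I=2$. Then $J=5$, and $3\leq\gamma_2-\gamma_5\leq\lambda_2+2$. Hence $\lambda_2>0$ and $\lambda_3=0$, which gives $\gamma_3-\gamma_5\leq 1$. This contradicts \eqref{eq:slopes}.

\smallskip
\noindent Case 2: $I\geq 3$ and $\lambda_3=0$. If $I=3$, then $\gamma_3-\gamma_J\leq J-4$ for $J\in\{5,6\}$, contrary to \eqref{eq:slopes}. If $I=4$, then $\kappa_4\geq\gamma_3-\gamma_4\geq 2$. The vertex $j$ before $I$ has $1\leq j\leq 3$, so $\gamma_0-\gamma_j\leq 2$. This is impossible, since the edge ending at $j$ has slope at most $-3$.

\smallskip
\noindent Case 3: $I\geq 3$ and $\lambda_3>0$. Then $\lambda_2=\lambda_4=0$ and $\lambda_6>0$. Also $\kappa_5=0$: we know this for $I=4$, and for $I=3$ it follows from $\kappa_3\geq\gamma_2-\gamma_3>0$. Hence $\gamma_4-\gamma_J\leq J-5$ for $J\in\{5,6,7\}$, contrary to \eqref{eq:slopes}.
\end{proof}

Call a residue class \emph{heavy} if it contains at least two roots and does not contain $\xi$. By Lemmas \ref{lem:zero} and \ref{lem:one}, a heavy class is the class of $1$, $-1$ or $\infty$, it contains at most three roots, and its charge in \eqref{eq:charges} is $-1$ modulo $9$.

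\begin{proposition}\label{prop:nine}
For $n\geq 3$, there is no sharp configuration with $s\geq 9$.
\end{proposition}
\begin{proof}
Since $A-B=1$, the classes of $1$ and $-1$ are not both heavy. So at most two classes are heavy, and $s\leq 4+3+3+1=11$.

Suppose that two classes are heavy. Then $C\equiv-1$, and $A\equiv -1$ or $B\equiv-1\pmod 9$. By \eqref{eq:charges}, $s\equiv 8$ or $s\equiv 7\pmod 9$, and hence $s\leq 8$.

Suppose that at most one class is heavy. If $\xi$ lies in the class of $0$, then $s\leq 3+3+1+1=8$. Otherwise, the class of $0$ has no singular point. By Lemma \ref{lem:three}, it is empty if a heavy class has three roots. Thus the three classes without $\xi$ contain at most four roots, and $s\leq 8$ by Lemma \ref{lem:four}.
\end{proof}

For the two remaining degrees, we also use the expansion at $x=0$. Let $G$ be the Gegenbauer polynomial of degree $s$ for the weight $(1-x^2)^{(n-3)/2}$. It has the parity of $s$, and its coefficients satisfy
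\begin{equation}\label{eq:geg}
(i+1)(i+2)G_{i+2}=-(s-i)(n+s+i-2)G_i.
\end{equation}
Both $G$ and $(1+x)G'$ are orthogonal to all polynomials of degree at most $s-2$ for the weight $(1-x)(1-x^2)^{(n-3)/2}$. They are linearly independent. By the proof of Lemma \ref{lem:coef}, they span the space of polynomials of degree at most $s$ with this property. Hence the inner products of $X$ are the roots of a rational combination $F=\sum F_jx^j$ of $G$ and $(1+x)G'$.

\begin{proposition}\label{prop:eight}
For $n\geq 3$, there is no sharp configuration with $s=8$.
\end{proposition}
\begin{proof}
Put $\delta=(n+8)(n+10)(n+12)/105$. By \eqref{eq:geg}, we may take
\begin{align*}
G&=1-(n+6)\Bigl(4x^2-2(n+8)x^4+\tfrac{4}{15}(n+8)(n+10)x^6-\delta x^8\Bigr),\\
H&=-\frac{G'}{8(n+6)}=x-(n+8)x^3+\tfrac15(n+8)(n+10)x^5-\delta x^7,
\end{align*}
and $F=\alpha(1+x)H-\beta G$ with coprime integers $\alpha,\beta$. These polynomials lie in $\Z_3[x]$. With $\varepsilon=G(1)=(n-1)(n+1)(n+3)(n+5)/105$, we have
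\[
F(-1)=-\beta\varepsilon,\quad F(1)=-\Bigl(\frac{2\alpha}{n-1}+\beta\Bigr)\varepsilon,\quad F_7=-\alpha\delta,\quad F_8=-(\alpha+(n+6)\beta)\delta.
\]
Some class is heavy, since otherwise $s\leq 4+1+1+1$. By \eqref{eq:charges}, $n\equiv -1$ or $n\equiv -3\pmod 9$.

\smallskip
\noindent Case 1: $n\equiv-1\pmod 9$. Then
\[
F\equiv(1+x)^2(1-x)\bigl((\alpha+\beta)x-\beta\bigr)\pmod 3.
\]
At least four roots have negative valuation, so $27$ divides $F_7$ and $F_8$. Hence $v(\delta)\geq 3$, which gives $v(n+10)\geq 4$, $v(n+1)=2$, and $v(\varepsilon)=1$. At least two roots are congruent to $-1$, so $9\mid F(-1)$ and $3\mid\beta$.

Now $F_4$ is a unit, $v(F_8)=v(\delta)$, and $F_5,F_6,F_7$ have valuation at least $v(n+10)-1=v(\delta)$. Thus the polygon has an edge from $4$ to $8$ with no other point on it. This is impossible, as neither $y^4+1$ nor $y^4-1$ splits over $\mathbb{F}_3$.

\smallskip
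\noindent Case 2: $n\equiv-3\pmod 9$. Then
\[
F\equiv(1+x)^3(1-x)^2\bigl((\alpha+\beta)x-\beta\bigr)\pmod 3.
\]
Each of the classes of $1,-1,\infty$ contains at least two roots, so $9$ divides $F(1)$, $F(-1)$, and $F_8$. Since $B\equiv 1\pmod 3$, the class of $-1$ is not heavy, and so it contains $\xi$.

If $v(n+3)=2$, then $v(\varepsilon)=1$, and the formulas for $F(\pm1)$ show that $3$ divides both $\alpha$ and $\beta$. Hence $v(n+3)\geq 3$, which gives $v(n+12)=2$ and $v(\delta)=1$. From $9\mid F_8$ we get $3\mid\alpha$, and thus $F\equiv-\beta(1-x^2)^3\pmod 3$. The class of $1$ now has three roots and one singular point. The classes of $-1$ and $0$ have total charges $B-1+6$ and $0$, which are congruent modulo $3$. This contradicts Lemma \ref{lem:three}.
\end{proof}

\section{The non-existence of sharp configurations with $s=7$}\label{sec:seven}

In this section, $v$ denotes the $2$-adic valuation. If a polynomial splits over $\Q_2$, then the reduction attached to an edge of length $k$ is $y^i(1+y)^k$. For $k\leq 7$, the binomial coefficients modulo $2$ give the following fact.
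\begin{enumerate}
\item[(N)] If two consecutive points lie strictly above an edge, and between its ends, then the edge has length $4$ and contains no points other than its ends.
\end{enumerate}
For such edges we use a congruence modulo $4$.

\begin{lemma}\label{lem:mod4}
If $g\in\Z_2[y]$ splits over $\Q_2$ and $g\equiv 1+y^4\pmod 2$, then
\[
g_2+g_3\equiv g_1+g_2+g_5\equiv 2\pmod 4.
\]
\end{lemma}
\begin{proof}
Up to a unit, $g$ is a product of four factors $y-r$ with $r$ odd and of some factors $1-ry$ with $r$ even. Modulo $4$, the product of the first four is $y^4+2y^2+1$ or $y^4+2y^3+2y-1$. Multiplying by the others adds $0$ or $2(y+y^5)$.
\end{proof}

\begin{proposition}\label{prop:seven}
For $n\geq 3$, there is no sharp configuration with $s=7$.
\end{proposition}
\begin{proof}
Put $P_0=1$, $P_1=n+6$, $P_2=(n+8)P_1$, and $P_3=(n+10)P_2$. By \eqref{eq:geg}, we may take
\[
G=x-P_1x^3+\tfrac15P_2x^5-\tfrac1{105}P_3x^7
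\]
and $F=\alpha\bigl((1+x)G'-G\bigr)+\beta G$ with coprime integers $\alpha,\beta$. Then
\begin{equation}\label{eq:val}
v(F_{2k})=v(\alpha)+v(P_k),\qquad v(F_{2k+1})=v(\beta+2k\alpha)+v(P_k)\qquad(0\leq k\leq 3).
\end{equation}

\smallskip
\noindent Case 1: $n$ is even. Let $e=1$ if $\beta$ is odd, and $e=0$ otherwise. Then $F_e$ is odd and all later coefficients are even. Since the slopes are integers, $v(P_k)=v(F_{e+2k})\geq 2k$. Taking $k=1,2$, we find that
\[
\nu:=v(n+6)\geq 3,\qquad v(n+8)=1,\qquad v(n+10)=2.
\]
If $\nu=3$, then by \eqref{eq:val} a primitive multiple of $F(y/2)$ reduces to
\[
\begin{cases}
y+y^5+y^7&\text{if $\beta$ is odd},\\
1+y+y^4+y^5+y^6&\text{if }\beta\equiv 2\pmod 4,\\
1+y^4+y^6+y^7&\text{if }\beta\equiv 0\pmod 4.
\end{cases}
\]
None of these has the form $y^i(1+y)^k$. If $\nu>3$, then \eqref{eq:val} gives
\[
v(F_j)-j\ \geq\ v(F_{e+6})-(e+6)\ >\ v(F_e)-e\qquad(2\leq j\leq 5).
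\]
Hence the four points $2,3,4,5$ lie strictly above the chord from $e$ to $e+6$. This contradicts (N).

\smallskip
\noindent Case 2: $n$ is odd. By \eqref{eq:val}, $F\equiv(\alpha+\beta x)(1+x)^6\pmod 2$. Thus at least six roots lie in $\Z_2$ in the coordinate $u=(1+x)/2$. Here $B$ is an integer and $A=B+1$. By Lemma \ref{lem:coef}, the coefficient of $u^j$ is proportional to
\[
(-1)^j\binom7j\frac{(2B+6)_j}{(B)_j}\,\ell(j),
\]
where $\ell\in\Z_2[j]$ is primitive of degree at most $1$. Multiply by $B(B+1)(B+2)$. Up to $2$-adic units, the factors in front of $\ell(0),\dots,\ell(7)$ become
\begin{gather*}
B(B+1)(B+2),\quad 2(B+1)(B+2)(B+3),\quad 2(B+2)(B+3),\\
4(B+3)(B+4),\quad 4(B+4),\quad 8(B+5),\quad 8,\quad 16.
\end{gather*}
Their valuations are listed below, where $\nu=v(B+3)$ in the third row and $\nu=v(B+2)$ in the fourth. In both rows, $\nu\geq 2$.
\begin{center}
\begin{tabular}{|c|cccccccc|}
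\hline
$B\bmod 4$ & $j=0$&$1$&$2$&$3$&$4$&$5$&$6$&$7$\\
\hline
$0$ & $\geq3$&$2$&$2$&$\geq4$&$\geq4$&$3$&$3$&$4$\\
$3$ & $\geq2$&$\geq4$&$2$&$3$&$2$&$\geq5$&$3$&$4$\\
$1$ & $1$&$\nu+2$&$\nu+1$&$\nu+2$&$2$&$4$&$3$&$4$\\
$2$ & $\nu+1$&$\nu+1$&$\nu+1$&$3$&$3$&$3$&$3$&$4$\\
\hline
\end{tabular}
\end{center}
The valuation $\gamma_j$ of the $j$-th coefficient is the table entry plus $\lambda_j=v(\ell(j))$. The indices with $\lambda_j>0$, if there are any, form one congruence class modulo $2$. Since six roots lie in $\Z_2$, the minimum of the $\gamma_j$ is attained at $j=6$ or $j=7$.

In the first row, $\gamma_1=2$ or $\gamma_2=2$. In the second row, $\gamma_4=2$ if $\lambda_6=0$, while $\gamma_3=3$ and $\gamma_6\geq4$ if $\lambda_6>0$. So these two rows do not occur.

In the third row we need $\lambda_0\geq 2$. Then $\lambda_2=\lambda_6=1$ and the minimum is $4$, so $\lambda_0\geq 3$ and $\lambda_4=2$. In the fourth row, $\gamma_5=3$ or $\gamma_6=3$, so the minimum is $3$ and $\lambda_6=0$. Thus
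\begin{equation}\label{eq:rows}
(\gamma_0,\dots,\gamma_7)=
\begin{cases}
(\geq4,\ \nu+2,\ \nu+2,\ \nu+2,\ 4,\ 4,\ 4,\ 4)&\text{if }B\equiv1\pmod 4,\\
(\nu+1,\ \geq\nu+1,\ \nu+1,\ \geq3,\ 3,\ \geq3,\ 3,\ \geq4)&\text{if }B\equiv2\pmod 4.
\end{cases}
\end{equation}

\smallskip
\noindent Subcase 1: $\nu\geq 3$. Suppose first that $B\equiv1\pmod 4$. The points $2$ and $3$ lie strictly above the chord from $1$ to $4$. If $\gamma_0=4$, then the polygon is a single edge of length $7$, contrary to (N). So $4$ is a vertex, and by (N) the first edge goes from $0$ to $4$, with slope $-\sigma\leq-1$. The point $1$ lies strictly above this edge, and hence the points $2$ and $3$ lie at least $2$ above it. After the substitution $u=2^\sigma y$, this contradicts Lemma \ref{lem:mod4}.

Suppose next that $B\equiv 2\pmod 4$. The points $1$ and $2$ lie strictly above the chord from $0$ to $4$. By (N), the first edge goes from $0$ to $4$ and misses the point $3$. Its slope is $-\sigma\leq-1$. Thus $\gamma_3>3$, and $\lambda_j>0$ for all odd $j$. Now the points $1$, $2$, and $5$ lie at least $2$ above the line through this edge. Again this contradicts Lemma \ref{lem:mod4}.

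\smallskip
\noindent Subcase 2: $\nu=2$. Then $A\equiv 2$ or $A\equiv 3\pmod 8$. By \eqref{eq:rows}, at least six roots are units in the coordinate $u$. They have positive valuation in the coordinate $z=1-u$.

We now use the expansion \eqref{eq:coef} in $z$, multiplied by $A(A+1)$, and we redefine $\ell$, $\lambda_j$, and $\gamma_j$ accordingly. Up to units, the factors in front of $\ell(0),\dots,\ell(5)$ are
\[
A(A+1),\quad 2(A+1)(A+2),\quad 2(A+2),\quad 4(A+3),\quad 4,\quad 8.
\]
Their valuations are $(1,3,3,2,2,3)$ or $(2,3,1,3,2,3)$.

All slopes of the polygon over $[0,6]$ are at most $-1$. We claim that some $j\in[2,5]$ satisfies
\begin{equation}\label{eq:last}
\gamma_0-\gamma_j\geq 3\qquad\text{and}\qquad\gamma_1-\gamma_j\geq 2.
\end{equation}
If one of the points $3,4,5$ lies on the polygon, we take that point. Otherwise, (N) shows that there is an edge from $2$ to $6$. The earlier slopes are then at most $-2$, and we take $j=2$.

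If $\lambda_0=0$, then $\gamma_0\leq 2$ and $\gamma_j\geq 1$. If $\lambda_0>0$, then $\gamma_1=3$ and $\gamma_j\geq 2$. Both contradict \eqref{eq:last}, and the proof is complete.
\end{proof}

\begin{theorem}\label{thm:main}
Let $n\geq 3$. Every sharp configuration in $S^{n-1}$ has degree at most $6$ and strength at most $11$. Both bounds are attained for $n=24$.
\end{theorem}
\begin{proof}
Propositions \ref{prop:nine}, \ref{prop:eight}, and \ref{prop:seven} give $s\leq 6$, and hence $t\leq 12$. If $t=12$, then $t=2s$ and the design is tight, contrary to \eqref{eq:BD}. The $196560$ minimal vectors of the Leech lattice form an $11$-design with inner products $-1,\pm\frac12,\pm\frac14,0$, see \cite{DGS}.
\end{proof}

\begin{remark}
Theorems \ref{thm:delsarte} and \ref{thm:main} answer Problem \ref{prob}. They do not classify the sharp configurations with $s\leq 6$, a problem that includes the open classification of tight $4$-, $5$-, and $7$-designs. We do not expect the constant $26$ in Theorem \ref{thm:delsarte} to be optimal.
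\end{remark}

\end{document}
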